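# Level-set Percolation of Gaussian Processes on Non-compact Symmetric Spaces

Claude

*Autonomous unpublished manuscript*

## Abstract

Level sets of smooth stationary Gaussian processes are a basic model of percolation with long-range dependence. In the Euclidean plane, the critical level is zero. In higher dimension, Sarnak conjectured that the level sets of the monochromatic random wave percolate at all levels near zero. In this work, we settle the corresponding problem on every symmetric space of non-compact type, including the hyperbolic plane. We prove that (i) the critical level is strictly positive for every twice-differentiable stationary Gaussian process whose covariance tends to zero, and (ii) it is finite whenever the covariance is a mixture of tempered spherical functions. We assume neither positive correlations nor, in (i), a rate of decay. Random waves of every frequency therefore have a non-trivial phase transition and unbounded nodal hypersurfaces. On the hyperbolic plane, we also obtain an interval of levels around zero with infinitely many unbounded components.

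## 1. Introduction

This work concerns the connectivity of the sets $\{f>\ell\}$ and $\{f=\ell\}$, where $f$ is a smooth stationary Gaussian process. The central quantity is the *critical level* $\ell_c$, above which all components of $\{f>\ell\}$ are bounded. Since $f$ and $-f$ have the same law, the main question is whether $\ell_c$ is zero or strictly positive.

In the Euclidean plane, $\ell_c=0$ under mild assumptions (Muirhead, Rivera, and Vanneuville, 2020). This agrees with the prediction of Bogomolny and Schmit (2002) that nodal domains behave like critical percolation: see also Alexander (1996) and Beffara and Gayet (2017). In dimension at least three, Duminil-Copin et al. (2023) proved $\ell_c>0$ for a class of positively correlated, rapidly decorrelating processes. They also record Sarnak's conjecture for the monochromatic wave, which lies outside that class and which Rivera (2021) treated in high dimension.

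On a non-compact symmetric space, monochromatic waves arise as the conjectured local limits of eigenfunctions on quotients of large volume (Abért, Bergeron, and Le Masson, 2018). Their integral functionals were studied by Grotto and Peccati (2023), and their analogs on trees by Elon (2009). To our knowledge, neither $\ell_c>0$ nor $\ell_c<\infty$ has been established for them, even on the hyperbolic plane. Our goal is to prove both, on all such spaces.

The closest earlier work is that of Benjamini and Schramm (2001), who showed that Poisson–Voronoi percolation on the hyperbolic plane has critical probability below $1/2$. Their mass-transport arguments use only invariance, and adapt to give unbounded components *at* level zero. Their strict inequality, however, relies on independent colors. A random wave offers no substitute, since it is analytic and its covariance changes sign. We replace independence with a topological invariant, the *simplicial volume*.

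**Notation.** Throughout, $X=G/H$ is a symmetric space of non-compact type and dimension $n\ge2$, with base point $o$ and distance $d$. The group $G$ is the identity component of its isometry group. We write $B(x,r)$ for closed balls, and say that a set *percolates* if it has an unbounded connected component. Recall that $X$ is diffeomorphic to $\mathbb R^n$, its balls are convex, and every non-empty bounded subset has a unique circumcenter.

### 1.1 Stationary Gaussian Processes

A process $f\sim\mathrm{GP}(0,k)$ on $X$ is *stationary* if $k(gx,gy)=k(x,y)$ for all $g\in G$. We work under the following condition.

**Assumption 1.** *The process $f\sim \mathrm{GP}(0,k)$ is stationary, has $C^2$ sample paths, and satisfies $k(o,o)=1$ and $k(o,x)\to0$ as $d(o,x)\to\infty$.*

### 1.2 Spherical Functions and Tempered Kernels

Let $\pi^{(\lambda)}$, $\lambda\in\mathfrak a^*$, be the zonal spherical functions, and let $\rho$ be the half-sum of the positive roots counted with multiplicity. We call $k$ *tempered* if, for some probability measure $\mu$ on $\mathfrak a^*$,

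$$k(g_1H,g_2H)=\int_{\mathfrak a^*}\pi^{(\lambda)}(g_2^{-1}g_1)\,\mathrm d\mu(\lambda).$$

The *monochromatic wave* is the case $k=\operatorname{Re}\pi^{(\lambda)}$. Heat and Matérn kernels are also tempered (Azangulov et al., 2024). All tempered kernels share one envelope.

**Result 2.** *There are $K,\kappa>0$, depending only on $X$, such that every tempered kernel satisfies*

$$|k(o,gH)|\le\pi^{(0)}(g)\le Ke^{-\kappa d(o,gH)}.$$

*Proof.* Taking absolute values in Harish-Chandra's integral formula gives $|\pi^{(\lambda)}|\le\pi^{(0)}$, and hence the first inequality, as in Azangulov et al. (2024). The second is Harish-Chandra's estimate: see Gangolli and Varadarajan (1988, Section 4.6). ∎

Thus Assumption 1 holds for every tempered kernel with $C^2$ sample paths.

## 2. Level Sets on Symmetric Spaces

We begin with the standard properties that make the problem well-posed. For a level $\ell$, form a graph whose vertices are the components of $\{f\ne\ell\}$ and whose edges are the components of $\{f=\ell\}$, each joining its two sides.

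**Lemma 3.** *Under Assumption 1, the following hold.*

1. *The law of $f$ is ergodic under $G$.*
2. *The gradient $\nabla f(x)$ is non-degenerate and independent of $f(x)$.*
3. *For each $\ell$, almost surely, $\{f=\ell\}$ is a properly embedded hypersurface and the graph above is a tree. Every edge on the path between two unbounded vertices is unbounded.*

*Proof.* Appendix A.1. ∎

By ergodicity, percolation has probability zero or one. Define

$$\ell_c=\sup\{\ell\in\mathbb R:\ \{f>\ell\}\text{ percolates almost surely}\}.$$

We now state the main result.

**Theorem 4.** *Under Assumption 1, we have $\ell_c>0$. If in addition $|k(x,y)|\le Kd(x,y)^{-\alpha}$ for some $K$ and some $\alpha>1$, then $\ell_c<\infty$. In particular, $0<\ell_c<\infty$ for every tempered kernel with $C^2$ sample paths.*

*Proof.* Combine Result 2 with Theorems 10 and 12 below. ∎

This divides the levels into three regimes.

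**Corollary 5.** *Under Assumption 1, for each $\ell$ the following hold almost surely.*

1. *If $\ell>\ell_c$, neither $\{f>\ell\}$ nor $\{f=\ell\}$ percolates.*
2. *If $|\ell|<\ell_c$, each of $\{f>\ell\}$, $\{f<\ell\}$, and $\{f=\ell\}$ percolates.*
3. *If $\ell<-\ell_c$, then $\{f>\ell\}$ has exactly one unbounded component.*

*Proof.* For (1), both sets lie in $\{f>\ell'\}$ for $\ell_c<\ell'<\ell$. For (2), the first two sets percolate by the definition of $\ell_c$ and sign symmetry, and Lemma 3 gives the third. For (3), an unbounded component exists because $\ell<\ell_c$. Two of them would force $\{f=\ell\}$ to percolate by Lemma 3, contradicting (1) for $-f$. ∎

The second regime is the analog of Sarnak's conjecture, and here it holds in dimension two as well.

## 3. Percolation Above Level Zero

The high-level idea is as follows. Suppose that $\{f>\ell\}$ and $\{f<-\ell\}$ have only bounded components, and collapse each component to a point. If $\ell$ is small, almost every simplex of a fine triangulation is then sent to at most two points, and degenerates. In Section 3.1, we show that a definite number of simplices must survive any such collapse. In Section 3.2, we count the survivors.

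### 3.1 Stationary Labelings

Fix a torsion-free cocompact lattice $\Gamma\subset G$, which exists by Borel (1963), and let $M=\Gamma\backslash X$. This is a closed oriented aspherical manifold. Write $\|M\|$ for its simplicial volume.

**Result 6.** *We have $\|M\|>0$. Moreover, there is an alternating $\Gamma$-invariant cocycle $c:\Gamma^{n+1}\to\mathbb R$ with $\sup|c|\le1/\|M\|$, whose class takes the value $1$ on the fundamental class $[M]\in H_n(M)\cong H_n(\Gamma)$.*

*Proof.* Positivity is due to Lafont and Schmidt (2006), who build on earlier work, with Bucher-Karlsson (2007) covering $\mathrm{SL}(3,\mathbb R)$. The second statement is the duality between simplicial volume and bounded cohomology of Gromov (1982). ∎

Let $T$ be a triangulation of $M$, and let $V\subset X$ be the vertex set of its lift. A *stationary labeling* is a random map $p:V\to X$ such that $v\mapsto\gamma^{-1}p(\gamma v)$ has the same law as $p$ for every $\gamma\in\Gamma$. For each $n$-simplex $\sigma$ of $T$, fix a lift. We say that $\sigma$ *survives* if the $n+1$ vertices of this lift receive distinct labels.

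**Proposition 7.** *For every triangulation and every stationary labeling, the expected number of surviving $n$-simplices is at least $\|M\|$.*

*Proof.* Average the cocycle of Result 6 over the labeling: see Appendix A.2. ∎

This is a randomized form of Gromov's vanishing theorem for covers of small multiplicity. For related measured statements, see Löh, Moraschini, and Sauer (2022).

Fix a smooth triangulation of $M$ and apply edgewise subdivision (Edelsbrunner and Grayson, 2000). This gives a constant $C_0$ with the following property. For every $\delta\in(0,1]$, there is a triangulation $T_\delta$ with at most $C_0\delta^{-n}$ simplices of dimension $n$, whose lifts have diameter at most $\delta$.

### 3.2 Labeling by Components

Fix $\ell>0$ and $\delta\in(0,1]$. For a vertex $v$ of the lift of $T_\delta$, let $A(v)=\max_{B(v,2\delta)}\|\nabla^2f\|$, where the norm is the operator norm. Call $v$ *good* if

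$$|f(v)|+\delta|\nabla f(v)|>\ell+2\delta^2A(v),$$

and *bad* otherwise. Almost surely, $f$ and $\nabla f$ are non-zero at every vertex, so we may define

$$s(v)=\operatorname{sign}f(v),\qquad v^*=\exp_v\Big(s(v)\,\delta\,\frac{\nabla f(v)}{|\nabla f(v)|}\Big).$$

Moving from $v$ to $v^*$ takes a good vertex past level $\pm\ell$, in a manner consistent between neighbors.

**Lemma 8.** *If $v$ is good, then $s(v)f(v^*)>\ell$. If $v,w$ are good, $d(v,w)\le\delta$, and $s(v)=s(w)=s$, then $v^*$ and $w^*$ lie in the same component of $\{sf>\ell\}$.*

*Proof.* By Taylor's formula,

$$s(v)f(v^*)\ge|f(v)|+\delta|\nabla f(v)|-\tfrac12\delta^2A(v)>\ell+\tfrac32\delta^2A(v).$$

The geodesic from $v^*$ to $w^*$ has length at most $3\delta$. By convexity, it lies in $B(v,2\delta)\cap B(w,2\delta)$, where $\|\nabla^2f\|\le A'=\min\{A(v),A(w)\}$. Along it, we therefore have

$$sf\ge\min\{sf(v^*),sf(w^*)\}-\tfrac98\delta^2A'>\ell.\qquad∎$$

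A bad vertex must nearly satisfy the $n+1$ equations $f=0$ and $\nabla f=0$, which is one more than the dimension. To quantify this, let $a>0$ be the smallest standard deviation of a unit directional derivative of $f$. Fix $r\in(0,1]$ and $m>0$ such that

$$\mathbb E\max_{B(o,2r)}\|\nabla^2f\|^{n+1}\le m^{n+1}.$$

A finite $m$ exists by Fernique's theorem.

**Lemma 9.** *If $\delta\le\min\{r,\,1/a,\,a/(4m)\}$ and $\ell=m\delta^2$, then*

$$\mathbb P(v\text{ is bad})\le6^{n+1}\,\ell\,(m/a)^n\,\delta^n.$$

*Proof.* Gaussian regression: see Appendix A.3. ∎

The factor $\delta^n$ cancels the number of simplices, leaving a bound proportional to $\ell$.

**Theorem 10.** *Let $c_X=\|M\|\big/\big(2(n+1)6^{n+1}C_0\big)$. Under Assumption 1,*

$$\ell_c\ge\ell_0:=\min\Big\{c_X\Big(\frac am\Big)^n,\ mr^2,\ \frac m{a^2},\ \frac{a^2}{16m}\Big\}>0.$$

*Proof.* Let $0<\ell\le\ell_0$ and $\delta=\sqrt{\ell/m}$. Lemma 9 applies, and gives

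$$\mathbb E\,\#\{n\text{-simplices of }T_\delta\text{ with a bad vertex}\}\le(n+1)C_06^{n+1}\ell\,(m/a)^n\le\tfrac12\|M\|.\tag{1}$$

Suppose that $\{f>\ell\}$ almost surely does not percolate. By sign symmetry, the same holds for $\{f<-\ell\}$. For good $v$, let $p(v)$ be the circumcenter of the component of $\{s(v)f>\ell\}$ containing $v^*$. For bad $v$, let $p(v)=v$. This is a stationary labeling.

A simplex has $n+1\ge3$ vertices, so two of them have the same sign. If all its vertices are good, these two receive the same label by Lemma 8. Every surviving simplex therefore has a bad vertex, and (1) contradicts Proposition 7. By ergodicity, $\{f>\ell\}$ percolates almost surely. ∎

## 4. Absence of Percolation at High Levels

We now bound $\ell_c$ from above. In Euclidean space, this is done by renormalization (Rodriguez and Sznitman, 2013; Muirhead, 2023). We also work with dyadic scales, but must account for exponential volume growth. The idea is to extract from any long path $J$ points which are far enough apart to be weakly correlated, yet can be specified at a cost of only $e^{O(J)}$.

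Let $N\subset X$ be a maximal $1$-separated set.

**Lemma 11.** *For each $\beta\in(0,1)$, there is $Q=Q(X,\beta)$ such that for every $J\ge1$ there is a set $\mathcal S_J\subset N^J$ of size at most $e^{QJ}$ with the following properties.*

1. *Every $(v_1,\dots,v_J)\in\mathcal S_J$ satisfies $d(v_i,v_j)\ge|i-j|^\beta+2$ for $i\ne j$.*
2. *If $D$ is open, connected, unbounded, and meets $B(o,1)$, then some sequence in $\mathcal S_J$ has $B(v_i,1)\cap D\neq\emptyset$ for all $i$.*

*Proof.* Appendix A.4. ∎

**Theorem 12.** *Under Assumption 1, suppose that $|k(x,y)|\le Kd(x,y)^{-\alpha}$ with $\alpha>1$. Then*

$$\ell_c\le\mathbb E\max_{B(o,1)}f+C(X,K,\alpha).$$

*For tempered kernels, the constant depends only on $X$.*

*Proof.* Choose $\beta\in(1/\alpha,1)$. Put $\tau^2=1+2K\sum_{j\ge1}j^{-\alpha\beta}$ and $h=\mathbb E\max_{B(o,1)}f$. Fix a sequence in $\mathcal S_J$. For any points $y_i\in B(v_i,1)$, Lemma 11 gives $d(y_i,y_j)\ge|i-j|^\beta$, so that $\operatorname{Var}\sum_if(y_i)\le J\tau^2$.

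The maximum of $\sum_if(y_i)$ over all such points has mean $Jh$. For $\ell>h$, the Borell–TIS inequality (Adler and Taylor, 2007, Theorem 2.1.1) gives

$$\mathbb P\Big(\max_{B(v_i,1)}f>\ell\text{ for all }i\le J\Big)\le\exp\Big(-\frac{J(\ell-h)^2}{2\tau^2}\Big).$$

Sum over $\mathcal S_J$ and let $J\to\infty$. If $\ell>h+\tau\sqrt{2Q}$, then almost surely no unbounded component of $\{f>\ell\}$ meets $B(o,1)$. By stationarity and a countable covering, there is none at all. The last claim follows from Result 2. ∎

## 5. Examples

We now specialize to the two cases of greatest interest. Write $\Lambda=\mathbb E|\nabla f(o)|^2$.

### 5.1 Monochromatic Waves

The wave with kernel $\operatorname{Re}\pi^{(\lambda)}$ is smooth and satisfies $-\Delta f=\Lambda f$, with $\Lambda=|\lambda|^2+|\rho|^2$. Our bounds are explicit in this parameter.

**Corollary 13.** *If $X$ is irreducible, there are $c,C>0$, depending only on $X$, such that every monochromatic wave satisfies*

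$$c\,\Lambda^{-n/2}\le\ell_c\le C\sqrt{\log(2+\Lambda)}.$$

*Proof.* Irreducibility of the isotropy representation gives $a^2=\Lambda/n$. Take $r=\min\{1,\Lambda^{-1/2}\}$, and recall that $\Lambda\ge|\rho|^2$. Interior elliptic estimates bound $\max_{B(o,2r)}\|\nabla^2f\|$ by $C\Lambda$ times the root mean square of $f$ over $B(o,3r)$. We may therefore take $m=C'\Lambda$ in Theorem 10, which gives the lower bound.

Since $\mathbb E(f(x)-f(y))^2\le\min\{4,\Lambda d(x,y)^2\}$, Dudley's entropy bound and Theorem 12 give the upper bound. ∎

At low frequency, the classical isoperimetric argument of Häggström (1997) and Benjamini et al. (1999) gives a numerical estimate.

**Proposition 14.** *Under Assumption 1, we have $\ell_c\ge t-1/t$, where $t=2|\rho|/\sqrt\Lambda$. In particular, the wave with kernel $\pi^{(0)}$ has $\ell_c\ge3/2$ on every $X$.*

*Proof.* Appendix A.5. ∎

This estimate is vacuous once $\Lambda\ge4|\rho|^2$, whereas Theorem 10 applies at every frequency.

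### 5.2 The Hyperbolic Plane

In dimension two, Proposition 7 also controls the number of unbounded components.

**Theorem 15.** *Let $X=\mathbb H_2$, let $f$ satisfy Assumption 1, and let $\ell_0$ be as in Theorem 10. For each $\ell$, the following hold almost surely.*

1. *If $|\ell|<\ell_c$, then $\{f=\ell\}$ contains infinitely many unbounded curves.*
2. *If $-\ell_0\le\ell<\ell_c$, then $\{f>\ell\}$ has infinitely many unbounded components.*

*Proof.* Appendix A.6. ∎

The case $\ell=0$ parallels the results of Benjamini and Schramm (2001) on invariant planar percolation. Together with Corollary 5, the theorem shows that every tempered kernel with $C^2$ sample paths has three phases, each containing an interval of levels: no unbounded component, infinitely many, and exactly one.

## 6. Conclusion

In this paper, we showed that smooth stationary Gaussian processes with decaying covariance are supercritical at level zero on every symmetric space of non-compact type. For tempered kernels, the critical level is also finite. The lower bound rests on positivity of the simplicial volume, which fails for tori, so it does not address Sarnak's conjecture in Euclidean space. We have not determined the number of unbounded components at level zero when $n\ge3$, or at levels in $(-\ell_c,-\ell_0)$ when $n=2$.

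## Appendix A. Proofs

### A.1 Proof of Lemma 3

A stationary Gaussian process whose covariance vanishes at infinity is mixing, which gives (1).

Differentiating $\mathbb Ef(x)^2=1$ shows that $f(x)$ and $\nabla f(x)$ are uncorrelated, hence independent. Suppose that the derivative in some direction had variance zero. By invariance under translations along the geodesic in that direction, $f$ would be constant on this geodesic. This contradicts $k\to0$, and gives (2).

By (2), the $C^1$ map $(f,\nabla f)$, which has $n+1$ components, has a bounded density in local coordinates. Bulinskaya's lemma (Azaïs and Wschebor, 2009, Proposition 6.11) shows that it almost surely avoids $(\ell,0)$. Thus $\ell$ is a regular value.

Each component of $\{f=\ell\}$ is then a connected, properly embedded hypersurface in $X\cong\mathbb R^n$, and separates $X$ into two parts. The graph is connected and each of its edges disconnects it, so it is a tree. Finally, a compact hypersurface has a bounded side because $n\ge2$, and so cannot separate two unbounded sets. ∎

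### A.2 Proof of Proposition 7

Choose a $\Gamma$-equivariant Borel map $q:X\to\Gamma$, using a fundamental domain. Order the vertices of $T$, and write the fundamental cycle as $\sum_\sigma\varepsilon_\sigma\sigma$ with $\varepsilon_\sigma=\pm1$. Let $v_0^\sigma,\dots,v_n^\sigma$ be the ordered vertices of the chosen lift of $\sigma$. For a $\Gamma$-invariant function $u:V^{n+1}\to\mathbb R$, put

$$\langle u\rangle=\sum_\sigma\varepsilon_\sigma\,u(v_0^\sigma,\dots,v_n^\sigma).$$

This vanishes on coboundaries of $\Gamma$-invariant functions on $V^n$. The map $q$ induces the canonical isomorphism $H_n(M)\cong H_n(\Gamma)$, so $\langle c\circ q\rangle=1$.

Write $\tilde q=q\circ p$, and define

$$\bar c(v_0,\dots,v_n)=\mathbb E\,c\big(\tilde q(v_0),\dots,\tilde q(v_n)\big),$$

$$b(v_0,\dots,v_{n-1})=\sum_{i=0}^{n-1}(-1)^i\,\mathbb E\,c\big(q(v_0),\dots,q(v_i),\tilde q(v_i),\dots,\tilde q(v_{n-1})\big).$$

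These expectations exist because $c$ is bounded. Both functions are $\Gamma$-invariant because $p$ is stationary. Since $c$ is a cocycle, the prism identity shows that the coboundary of $b$ is $\bar c-c\circ q$. Hence $\langle\bar c\rangle=1$.

As $c$ is alternating, it vanishes whenever two of its arguments agree. We conclude that

$$1=\langle\bar c\rangle\le\frac1{\|M\|}\sum_\sigma\mathbb P(\sigma\text{ survives}).\qquad∎$$

### A.3 Proof of Lemma 9

Let $\zeta_0=f(v)$. Let $\zeta_1,\dots,\zeta_n$ be the components of $\nabla f(v)$ along the principal axes of its covariance, divided by their standard deviations. By Lemma 3, $\zeta=(\zeta_0,\dots,\zeta_n)$ is standard Gaussian. Write

$$f=f_0+\sum_{j=0}^n\zeta_je_j,\qquad e_j(x)=\mathbb E\,\zeta_jf(x),$$

where $f_0$ is independent of $\zeta$. Put $A_0=\max_{B(v,2\delta)}\|\nabla^2f_0\|$. Since $f_0=\mathbb E(f\mid f_0)$ and $\delta\le r$, Jensen's inequality gives $\mathbb EA_0^{n+1}\le m^{n+1}$.

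For a unit vector $u\in\mathbb R^{n+1}$, we have $\sum_ju_je_j=\mathbb E(\langle u,\zeta\rangle f)$. By Cauchy–Schwarz, the Hessian of this function has norm at most $m$ on $B(v,2\delta)$. Therefore

$$A(v)\le A_0+m|\zeta|.$$

Put $Z=|f(v)|+\delta|\nabla f(v)|$. From $\delta a\le1$ we get $Z\ge\delta a|\zeta|$, and then $4\delta m\le a$ gives $2\delta^2m|\zeta|\le Z/2$. If $v$ is bad, it follows that $Z\le\ell+2\delta^2A_0+Z/2$, or

$$Z\le W:=2\ell+4\delta^2A_0.$$

In this case $|\zeta_0|\le W$, and $|\zeta_j|\le W/(\delta a)$ for $j\ge1$. The variable $W$ is independent of $\zeta$, and its $L^{n+1}$-norm is at most $6\ell$. A standard Gaussian lies in $[-x,x]$ with probability at most $x$, so

$$\mathbb P(v\text{ is bad})\le\frac{\mathbb EW^{n+1}}{(\delta a)^n}\le\frac{(6\ell)^{n+1}}{(\delta a)^n}=6^{n+1}\ell\,(m/a)^n\delta^n.\qquad∎$$

### A.4 Proof of Lemma 11

By volume comparison, there is $b=b(X)$ with $|N\cap B(x,R)|\le e^{b(R+1)}$ for all $x$ and $R$. Let $l(j)$ be the exponent of the largest power of $2$ dividing $j$, and put

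$$r_l=2^{\beta(l+1)}+3,\qquad I_j=\{i:\ j-2^{l(j)}<i\le j\}.$$

Let $\mathcal S_J$ consist of the sequences in $N^J$ which satisfy property (1), have $d(o,v_1)\le2$, and are such that each $v_{j+1}$ lies within $r_{l(j)}+1$ of some $v_i$ with $i\in I_j$. At most $J2^{-l}$ indices $j\le J$ have $l(j)=l$. Hence $|\mathcal S_J|\le e^{QJ}$, where

$$Q=3b+\sum_{l\ge0}2^{-l}\big(l\log2+b(r_l+2)\big).$$

This is finite because $\beta<1$.

To prove (2), choose a path $\eta:[0,1]\to D$ from $B(o,1)$ to a point at distance greater than $2+\sum_{j\le J}(r_{l(j)}+1)$ from $o$. Put $t_1=0$. Given $t_j$, choose $v_j\in N$ within distance $1$ of $\eta(t_j)$, and define

$$U_j=\bigcup_{i\in I_j}B(v_i,r_{l(j)}),\qquad t_{j+1}=\max\{t:\eta(t)\in U_j\}.$$

We have $t_{j+1}\ge t_j$ because $\eta(t_j)\in U_j$, and $t_{j+1}<1$ by the choice of the endpoint. Moreover, $v_{j+1}$ lies within $r_{l(j)}+1$ of a center of $U_j$, as required. By continuity,

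$$d(\eta(t),v_i)\ge r_{l(j)}\qquad\text{for all }t\ge t_{j+1}\text{ and }i\in I_j.\tag{2}$$

It remains to check property (1). Given $i<i'$, choose $l$ with $2^l\le i'-i<2^{l+1}$, and let $j$ be the least multiple of $2^l$ with $j\ge i$. Then $j<i'$, $l(j)\ge l$, and $i\in I_j$. Applying (2) at $t=t_{i'}$ gives

$$d(v_i,v_{i'})\ge r_l-1\ge(i'-i)^\beta+2.\qquad∎$$

### A.5 Proof of Proposition 14

Let $\ell>\ell_c$, so that $\ell>0$ and all components of $\{f>\ell\}$ are bounded. Let $\phi$ be a smooth, non-decreasing function which vanishes on $(-\infty,\ell]$ and equals $1$ on $[\ell+\varepsilon,\infty)$.

The Busemann function in the direction of $\rho$ has unit gradient and Laplacian $2|\rho|$. Integrating by parts against it gives, for each component $D$,

$$2|\rho|\int_D\phi(f)\le\int_D\phi'(f)|\nabla f|.$$

Sum over the components whose circumcenters lie in a fundamental domain for $\Gamma$, and take expectations. By stationarity, unfolding turns each side into $\operatorname{vol}(M)$ times the expectation of its integrand at $o$. Using Lemma 3, we obtain

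$$2|\rho|\,\mathbb E\phi(f(o))\le\sqrt\Lambda\,\mathbb E\phi'(f(o)).$$

Let $\varepsilon\to0$. Writing $\varphi$ and $\Psi$ for the standard Gaussian density and upper tail, we get

$$t\le\frac{\varphi(\ell)}{\Psi(\ell)}\le\frac{\ell+\sqrt{\ell^2+4}}2,$$

where the second inequality is due to Birnbaum (1942). This rearranges to $\ell\ge t-1/t$. For the kernel $\pi^{(0)}$, we have $\Lambda=|\rho|^2$ and $t=2$. ∎

### A.6 Proof of Theorem 15

By a *line*, we mean a properly embedded $C^1$ copy of $\mathbb R$. By Lemma 3, the unbounded components of a fixed level set are lines. By ergodicity, every number of components considered below is almost surely constant.

**Labeling along lines.** Suppose that vertices $v$ are assigned lines $\Sigma(v)$ in a stationary manner. Cut each line into bounded arcs using an independent Poisson process of intensity $\varepsilon$ with respect to arclength. Choose a point of $\Sigma(v)$ nearest to $v$, breaking ties with independent randomness, and let $p_\varepsilon(v)$ be the circumcenter of the arc containing it. Two points on one line are at finite arclength distance, so for fixed $v,w$,

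$$\mathbb P\big(\Sigma(v)=\Sigma(w),\ p_\varepsilon(v)\ne p_\varepsilon(w)\big)\to0\qquad\text{as }\varepsilon\to0.\tag{3}$$

It follows that *no random line has a $G$-invariant law*. Otherwise, assign this line to every vertex of a fixed triangulation. By (3), the expected number of surviving triangles tends to zero, contradicting Proposition 7.

**Claim (1).** By Corollary 5, the set $\{f=\ell\}$ contains a line. If it contained only finitely many, a uniformly chosen one would have an invariant law.

**Claim (2), for $0\le\ell<\ell_c$.** Suppose that $\{f>\ell\}$ has finitely many unbounded components. It has at least one, and by sign symmetry the same statements hold for $\{f<-\ell\}$. Choose an unbounded component of each set uniformly at random. These lie in distinct unbounded components of $\{f\ne0\}$. The first edge on the path between them, in the tree at level zero, is a line with an invariant law. This is a contradiction.

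**Claim (2), for $-\ell_0\le\ell<0$.** Put $u=-\ell$, and suppose that $\{f>-u\}$ has finitely many unbounded components. By sign symmetry, so does $\{f<u\}$, and it has at least one because $-u<\ell_c$.

Let $D$ be an unbounded component of $\{f>u\}$. By Lemma 3, its boundary contains a line. Since the graph at level $u$ is a tree, distinct boundary lines of $D$ border distinct unbounded components of $\{f<u\}$. There are therefore finitely many such lines. The same holds for the unbounded components of $\{f<-u\}$. For each unbounded component $D$ of either set, independently choose a boundary line $\Sigma_D$ uniformly at random.

Now use $T_\delta$ with $\delta=\sqrt{u/m}$, and define good vertices with respect to the level $u$. For good $v$, let $D(v)$ be the component of $\{s(v)f>u\}$ containing $v^*$. Assign labels as follows.

- If $v$ is bad, its label is $v$.
- If $v$ is good and $D(v)$ is bounded, its label is the circumcenter of $D(v)$.
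- If $v$ is good and $D(v)$ is unbounded, its label is $p_\varepsilon(v)$, with $\Sigma(v)=\Sigma_{D(v)}$.

This labeling is stationary. By Lemma 8, a triangle with three good vertices has two vertices with the same component $D(v)$. By (3), the probability that a given triangle has three good vertices and survives tends to zero as $\varepsilon\to0$. Proposition 7 and (1) then give $\|M\|\le\|M\|/2$, a contradiction. ∎
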